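\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{problem}{Problem}
\newtheorem{corollary}{Corollary}
\newcommand{\enp}{\hfill$\blacksquare$}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Nc}{\bar N}

\begin{document}
\title{Fully Dynamic Load Balancing with Sublogarithmic Reassignment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Unit jobs arrive and depart online, each with an arbitrary set of permitted machines out of $n$. Algorithms from the 1990s keep the maximum load within a constant factor of the optimum with $O(\log n)$ amortized reassignments per job. It is shown that the logarithm is not necessary. For every integer $2\le q\le\log\log n$, a randomized algorithm keeps the load within a factor $O(q)$ of the current optimum at all times. Against an oblivious adversary, it makes $O(q^2(\log n)^{2/q}(\log\log n)^2)$ expected amortized reassignments. Hence, for any $\epsilon>0$, a constant ratio is achieved with $O(\log^\epsilon n)$ reassignments, and ratio $O(\log\log n)$ is achieved with $O((\log\log n)^4)$. The algorithm iterates a local repair step. Its analysis treats repairs as harvests of credit, which is spent or deferred as adjacent epochs are merged.
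\end{abstract}

\begin{IEEEkeywords}
Online load balancing, restricted assignment, temporary jobs, recourse, dynamic matching.
\end{IEEEkeywords}

\section{Introduction}

Online load balancing under restricted assignment has been studied for over thirty years. If jobs are never moved, the best competitive ratio on $n$ machines is $\Theta(\log n)$ when jobs are permanent~\cite{ANR}, and it is $\Omega(\sqrt n)$ when they may depart~\cite{ABK}. Reassignment helps greatly. Phillips and Westbrook~\cite{PW} obtained ratio $O(\log n)$ under departures with $O(1)$ amortized reassignments. For unit jobs, a constant ratio is possible with $O(\log n)$ amortized reassignments~\cite{AAPW,West}. Without departures, both quantities can be made constant~\cite{GKS,BKPPS}. With departures, we know of no algorithm for arbitrary permitted sets that makes both $o(\log n)$.

In this paper we give such an algorithm, and so answer the question of whether a constant ratio needs logarithmically many reassignments. The answer is no. Ratio $O(q)$ is achieved with $(\log n)^{2/q}$ reassignments, up to a power of $\log\log n$. The bound depends neither on the number of jobs nor on the sizes of the permitted sets.

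The closest recent work concerns jobs with exactly two permitted machines, that is, dynamic edge orientation. There the $O(\log n)$ bound of Brodal and Fagerberg~\cite{BF} stood until Hiken and Wein~\cite{HW} obtained $O(\alpha\log\log n)$ for arboricity $\alpha$, and it has since been lowered further~\cite{LL,IL}. The route of~\cite{HW} is to build a good offline schedule and then use the fact that the algorithm of~\cite{BF} competes with every such schedule. That fact relies on an evicted job having only one other place to go. In our setting an evicted job may have $n-1$ other places, and the one used by an offline schedule may be recognizable only in hindsight.

We therefore show that a good schedule exists inside short \emph{menus} of machines that can be computed online. The approach resembles the work of Antepli, Uysal-Biyikoglu and Erkal~\cite{AUE} on energy harvesting links, which adapts the FlowRight algorithm of~\cite{UG}. There, allocations are constant over epochs, a resource is harvested at discrete instants, two adjacent epochs are treated at a time, and part of each harvest is deferred. Here the harvests are the repairs made by the algorithm. Whenever two adjacent epochs are merged, a bounded amount of credit is deferred and the surplus pays for the jobs passing through. No theorem of~\cite{AUE} is used.

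Several tools are borrowed. Resetting an overloaded machine comes from~\cite{BF}, and analyzing arbitrary sequences of resets from~\cite{KS}. The auction is Bertsekas's~\cite{Bert}, with an analysis in the spirit of~\cite{GKS}. The sampling rule is weighted majority~\cite{LW}, and the count of executions follows Moser and Tardos~\cite{MT}. The use of tiers to track the current optimum follows~\cite{West}.

Section~\ref{sec:model} gives the model. Section~\ref{sec:prob} reduces the problem to rounds and constructs the offline schedules. The algorithm and the main theorem are in Section~\ref{sec:alg}. Section~\ref{sec:cx} discusses complexity, Section~\ref{sec:ex} gives an example, and Section~\ref{sec:end} concludes.

\section{Restricted Assignment}
\label{sec:model}

There are $n\ge16$ machines. A job $c$ has a nonempty set $\Gamma(c)$ of permitted machines. The load of a machine is the number of jobs assigned to it. A set of jobs is \emph{$a$-feasible} if it has an assignment with all loads at most $a$, and $\OPT$ is the least such $a$ for the jobs now present.

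An update is an arrival or a departure, and departure times are not known in advance. The sequence of updates starts from the empty set and is independent of the algorithm's random choices. An algorithm is \emph{$\beta$-competitive} if after every update all present jobs are assigned and all loads are at most $\beta\cdot\OPT$. Amortized costs are per arrival. We write $\log$ for $\log_2$.

Fix an integer $2\le q\le\log\log n$, and put
\[
K=\lceil(\log n)^{1/q}\rceil,\qquad L=K^q,\qquad \rho=\lceil\log(2L)\rceil,\qquad \tau=4qK\rho .
\]
Then $K\le2(\log n)^{1/q}$ and $\log n\le L\le\log^2n$. In particular $\rho=O(\log\log n)$.

The menus will use an \emph{auction}, which handles arrivals only. Every machine has $2a$ slots, each of initial price $0$. Suppose a job that has made $b$ bids is offered to the auction. It finds a cheapest slot on its permitted machines, of price $\pi$ say.
\begin{enumerate}
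\item If $\pi+(3/2)^b>L$, the job is \emph{dropped} for good.
\item Otherwise it \emph{bids}: it takes the slot and raises the price to $\pi+(3/2)^b$. The previous holder, if any, is offered next.
\end{enumerate}

\begin{prop}
\label{prop:auction}
Each job bids at most $2\rho$ times. Suppose that $E$ distinct jobs are offered, and that all but $g$ of them form an $a$-feasible set $G$. Then at most $g+E/L$ jobs of $G$ are dropped.
\end{prop}

\emph{Proof.} See Appendix A.

\section{Problem Definition}
\label{sec:prob}

It suffices to solve a version with a known load bound and a bounded horizon.

\begin{problem}
\label{pr:rounds}
\textbf{Load Balancing in Rounds.} An integer $a\ge1$ is given. There are $m$ jobs and at most $2^L$ rounds, numbered from $0$. Job $c$ is present in an interval $I_c$ of rounds. The jobs present in a round form an $a$-feasible set, which is revealed when the round begins. Assign them in every round, keeping the loads and the total number of placements of jobs on machines small.
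\end{problem}

\begin{lemma}
\label{lem:red}
Let $\beta,\gamma\ge1$. Suppose that for every $a$, Problem~\ref{pr:rounds} has an online solution with loads at most $\beta a$ and at most $\gamma m$ expected placements. Then the problem of Section~\ref{sec:model} has an $O(\beta)$-competitive algorithm with $O(\gamma)$ expected amortized reassignments.
\end{lemma}

\emph{Proof.} See Appendix B.

An \emph{epoch of height $l$}, for $0\le l\le L$, is an interval of rounds $\{k2^l,\dots,(k+1)2^l-1\}$. For each round $t$, compute deterministically an assignment $M_t$ of the present jobs with loads at most $a$. For an epoch $x$ with first round $t$, put $M_x=M_t$.

A \emph{band of scale $d$}, for $0\le d<q$, is a set of heights $\{i+1,\dots,i+K^d\}\subseteq\{1,\dots,L\}$ with $i$ a multiple of $K^d$. Every positive height lies in one band of each scale. Every interval of positive heights is a disjoint union of at most $2qK$ bands. There are at most $L$ bands of positive scale.

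Let $X=\{i+1,\dots,j\}$ be a band of positive scale and $\hat x$ an epoch of height $j$. The \emph{cell} $(X,\hat x)$ is a separate copy of the auction. Consider a job whose first round $r$ lies in $\hat x$. It is offered to the cell in the last round of the height-$i$ epoch containing $r$, provided it is present in that round. Cells are updated at the start of a round and are never told of departures. They serve only to suggest machines.

The \emph{menu} of job $c$ in round $t\in I_c$ consists of the following machines.
\begin{enumerate}
\item The machine $M_x(c)$, for each epoch $x\ni t$ whose first round is in $I_c$.
\item If $t$ is not the first round $r$ of $c$, let $l$ be the least height of an epoch containing both. For each band $X\ni l$ of positive scale, the menu includes the machine that $c$ now holds, if any, in the cell $(X,\hat x)$ with $r\in\hat x$.
\end{enumerate}
A menu is a nonempty subset of $\Gamma(c)$ of size at most $L+q\le2^\rho$. It is a deterministic function of the input so far.

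The algorithm will occasionally \emph{reset} a machine. For the rest of this section, let $N(s,t)$ be arbitrary nonnegative integers, read as the number of resets of machine $s$ in round $t$. Let $P$ be their total, and let $N(s,x)=\sum_{t\in x}N(s,t)$.

A \emph{plan} for $c$ on a set of rounds picks a machine $s(t)$ from the menu in each of these rounds. A \emph{run} is a maximal interval of rounds with the same machine. The \emph{cost} of the plan is
\[
\rho\cdot(\text{number of runs})+\sum_tN(s(t),t).
\]
Cost is subadditive when plans on disjoint sets are joined. Plans may depend on the future, and they have no load constraint.

Regard each reset as a harvest of one unit of credit, and let an epoch defer at most $\tau$ units: $\Nc(s,x)=\min\{\tau,N(s,x)\}$. When two adjacent epochs $x',x''$ merge into $x$, they release the surplus
\[
w(s,x)=\Nc(s,x')+\Nc(s,x'')-\Nc(s,x)\ \ge\ 0 .
\]

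\begin{lemma}
\label{lem:credit}
The sum of $w(s,x)$ over all machines and all epochs of positive height is at most $P$. Moreover, let $x_i\subset\dots\subset x_j$ be epochs of consecutive heights, and put $y_l=x_l\setminus x_{l-1}$. Then
\[
\sum_{l=i+1}^j\Nc(s,y_l)\ \le\ \tau+\sum_{l=i+1}^jw(s,x_l),
\]
and the term $\tau$ may be omitted if $N(s,x_i)\ge\tau$.
\end{lemma}

\emph{Proof.} The first sum telescopes to at most $\sum_{s,t}\Nc(s,\{t\})\le P$. Along the chain, the two sums differ by exactly $\Nc(s,x_j)-\Nc(s,x_i)$. This is at most $\tau$, and it is zero if $N(s,x_i)\ge\tau$. \enp

We next specify the credit $\psi(c,x)$ that job $c$ may spend at epoch $x$. If $x=\{t\}$, it is $N(M_t(c),t)$ for $t\in I_c$, and zero otherwise. If $x$ has height $l\ge1$, it is the sum of $w(s,x)$ over the following machines $s$. For each band $X\ni l$, let $\hat x\supseteq x$ be the epoch of height $\max X$, and take
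\begin{enumerate}
\item the machine $M_{\hat x}(c)$, if $c$ is present in the first round of $\hat x$;
\item the machine that $c$ holds in the cell $(X,\hat x)$ in the last round of $x$, if any.
\end{enumerate}
For fixed $s$, $x$ and $X$, the first rule applies to at most $a$ jobs and the second to at most $2a$. Put $\Psi(c,y)=\sum_{x\subseteq y}\psi(c,x)$, and let $\Psi(c)$ be the sum over all epochs. By Lemma~\ref{lem:credit},
\begin{equation}
\label{eq:total}
\sum_c\Psi(c)\le aP+3qaP\le4qaP .
\end{equation}

The next lemma covers an epoch throughout which the job is present.

\begin{lemma}
\label{lem:epoch}
If $y\subseteq I_c$ is an epoch, then $c$ has a plan on $y$ of cost at most $4\tau+5\Psi(c,y)$.
\end{lemma}

\emph{Proof.} We use induction on the height of $y$, together with an operation that will be needed again later.

Take a chain as in Lemma~\ref{lem:credit}. Let $Y$ consist of its epochs $y_l$ that lie before $x_i$, or those that lie after $x_i$, or both. Suppose that these lie in $I_c$, that $s$ is on the menu throughout them, and that the present lemma holds for them. To \emph{follow $s$} on $Y$, stay on $s$ during $y_l$ if $N(s,y_l)<\tau$, and otherwise use the plan given by the lemma for $y_l$.

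In the second case $\Nc(s,y_l)=\tau$. The detour, together with one more run to resume $s$, then costs at most $4\tau+\rho+5\Psi(c,y_l)\le5\Nc(s,y_l)+5\Psi(c,y_l)$. The epochs in $Y$ form at most two intervals. By Lemma~\ref{lem:credit}, following $s$ costs at most
\begin{equation}
\label{eq:follow}
2\rho+5\tau+5\sum_{l=i+1}^jw(s,x_l)+5\sum_{y_l\in Y}\Psi(c,y_l),
\end{equation}
and the term $5\tau$ may be omitted if $N(s,x_i)\ge\tau$.

Call an epoch $z\subseteq y$ \emph{busy} if $N(M_x(c),z)\ge\tau$ for every epoch $x$ with $z\subseteq x\subseteq y$. An epoch that is not busy can be covered by one run, at cost at most $\rho+\tau$. So we may assume that $y$ is busy, and choose a minimal busy epoch $z$. If $z=\{t\}$, cover it with $M_t(c)$ at cost $\rho+\psi(c,z)$. Otherwise neither half of $z$ is busy, and $z$ can be covered at cost at most $2\rho+2\tau$.

Now take the chain of epochs $x_l$ from $z$ up to $y$. Split its heights above $z$ into at most $2qK$ bands. For a band whose top epoch in the chain is $\hat x$, follow $s=M_{\hat x}(c)$ on all the epochs $y_l$ of that band. They are smaller than $y$, so induction applies to them.

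Since $z$ is busy, $N(s,z)\ge\tau$, and the term $5\tau$ in \eqref{eq:follow} is absent. Also $w(s,x_l)\le\psi(c,x_l)$. The epoch $z$, the $x_l$ above it, and the subepochs of the $y_l$ are all distinct. The total cost is therefore at most
\[
2\rho+2\tau+4qK\rho+5\Psi(c,y)\le4\tau+5\Psi(c,y).
\]
\enp

It remains to cover the two ends of a job's life. The beginning is the reason for the cells, since no assignment computed before the job arrived contains it.

\begin{theorem}
\label{thm:plans}
For any numbers $N(s,t)$, there are plans for all jobs $c$ on their intervals $I_c$ with total cost at most
\[
U=20qaP+Bm,\qquad\text{where } B=70qK\rho\tau=280q^2K^2\rho^2 .
\]
\end{theorem}

\emph{Proof.} Let $\delta_c$ be the number of cells $(X,\hat x)$ that drop $c$ although $c$ is present in the last round of $\hat x$. Apply Proposition~\ref{prop:auction} to each cell, with $G$ the set of its entrants that are present in that round. A job enters at most $L$ cells. For each scale, there is at most one cell that it enters without surviving to the last round of $\hat x$. Hence
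\begin{equation}
\label{eq:drops}
\sum_c\delta_c\le(q-1)m+m=qm .
\end{equation}

Fix $c$, with first round $r$ and last round $e$. Cover these two rounds by $M_r(c)$ and $M_e(c)$. If $r<e$, let $h$ be the least height of an epoch containing both, so that they lie in different halves of it. We cover each half separately. The part of a cost that is not paid by terms $5\psi(c,x)$ is called \emph{overhead}.

\begin{enumerate}
\item \emph{The second half.} Take the chain $\{e\}=x_0\subset\dots\subset x_{h-1}$. The rounds still to be covered form the epochs $y_l$ that lie before $e$. The job is present in the first round of every $x_l$. Split $\{1,\dots,h-1\}$ into at most $2qK$ bands. In a band with top epoch $\hat x$, follow $M_{\hat x}(c)$ on those $y_l$. By \eqref{eq:follow}, the overhead is at most $6\tau$ per band.

\item \emph{The first half.} Take the chain $\{r\}=x_0\subset\dots\subset x_{h-1}$. The rounds still to be covered form the epochs $y_l$ that lie after $r$. The job is present in the last round of every $x_l$. Split $\{1,\dots,h-1\}$ into at most $2qK$ bands. While some band of positive scale has a cell that drops $c$, replace it by its $K$ sub-bands. At most $2qK+K\delta_c$ bands result.

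For a band $\{l\}$ of scale $0$, cover $y_l$, if needed, by Lemma~\ref{lem:epoch}. The overhead is at most $4\tau$.

For a band $X=\{i+1,\dots,j\}$ of positive scale, $c$ holds a slot in the cell $(X,x_j)$ from the last round of $x_i$ through the last round of $x_j$. Call $l\in X$ \emph{steady} if it holds the same machine from the last round of $x_{l-1}$ through the last round of $x_l$. Each unsteady height requires a separate bid other than the first, so there are fewer than $2\rho$ of them. For these heights $y_l$ lies after $r$, and we cover it by Lemma~\ref{lem:epoch}.

The steady heights form at most $2\rho$ intervals. On each interval $c$ holds a single machine $s$. This machine is on the menu during the relevant $y_l$, and $w(s,x_l)\le\psi(c,x_l)$ at each height of the interval. Follow $s$ there. By \eqref{eq:follow}, the overhead of the band is at most $2\rho(4\tau+2\rho+5\tau)\le20\rho\tau$.
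\end{enumerate}

No term $\psi(c,x)$ has been used twice. The plan for $c$ thus costs at most
\[
5\Psi(c)+2\rho+12qK\tau+20\rho\tau(2qK+K\delta_c).
\]
Sum over $c$ and apply \eqref{eq:total} and \eqref{eq:drops}. Since $2\rho+12qK\tau\le10qK\rho\tau$, the claim follows. \enp

\section{Online Scheduling with the Redraw Algorithm}
\label{sec:alg}

Redraw places jobs at random and repairs overloads locally. Put $\Delta=2000qa$.

\textbf{Initialization:} The life of a job is divided into \emph{phases}, the first of which begins on arrival. When a phase begins, the job copies its current menu into a \emph{list}, which stays fixed during the phase. For $s$ on the list, let $k_c(s)$ be the number of resets of $s$ since the phase began. Let $p_c$ be the probability distribution on the list proportional to $2^{-k_c(s)}$, extended by zero to the other machines. The phase is \emph{complete} once $k_c(s)\ge\rho$ for every $s$ on the list.

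\textbf{Local repair:} A machine whose load reaches $\Delta$ is \emph{reset}, and all its jobs are placed again. Algorithm~\ref{alg:redraw} gives the details.

\begin{algorithm}
\caption{One round of Redraw}
\label{alg:redraw}
\begin{algorithmic}[1]
\STATE Remove departed jobs. Compute $M_t$, update the cells, and form the menus.
\STATE Begin a phase for each new job, and put it in the queue.
\WHILE{the queue is not empty}
\STATE Take out the job $c$ of least index. Place it on a machine $s$ drawn from $p_c$.
\IF{$s$ now has $\Delta$ jobs}
\STATE Reset $s$: move all its jobs to the queue.
\STATE Increase $k_{c'}(s)$ for every present job $c'$ that has $s$ on its list.
\STATE Every job whose phase is complete begins a new phase and moves to the queue, unless it is there already.
\ENDIF
\ENDWHILE
\end{algorithmic}
\end{algorithm}

For a reset of $s$, let $\lambda=\sum_cp_c(s)$, summed over the present jobs just before the reset. We first bound these quantities on every execution, and then show that long executions are unlikely.

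\begin{lemma}
\label{lem:phases}
Stop an execution at any point. Suppose it has made $P$ resets and begun $\Phi$ phases, and let $U=20qaP+Bm$. Then $\rho\Phi\le U$, and the sum of $\lambda$ over the resets is at most $3U$.
\end{lemma}

\emph{Proof.} Apply Theorem~\ref{thm:plans} to the resets made so far. Consider a complete phase of $c$. The machine that the plan for $c$ uses when the phase begins is on the list. So either the plan starts a new run during the phase, or it pays for $\rho$ resets that occur during the phase. Each job has at most one incomplete phase, which we charge to its first run. Hence $\rho\Phi\le U$.

Within a phase, $\sum_s2^{-k_c(s)}$ starts at no more than $2^\rho$ and never falls below $2^{-\rho}$. A reset of $s$ multiplies it by $1-p_c(s)/2$. The values $p_c(s)$ at the resets during the phase therefore sum to at most $4\rho\ln2<3\rho$. Summing over phases gives $\sum\lambda\le3\rho\Phi\le3U$. \enp

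\begin{theorem}
\label{thm:stops}
With probability one, every round of Redraw stops, with all loads below $\Delta$. The expected total number of placements is at most $64Bm$.
\end{theorem}

\emph{Proof.} The load bound is immediate. Record one \emph{entry} for each placement. It is blank if no reset follows. Otherwise it is the pair $(s,F)$, where $s$ is the machine reset and $F$ is its set of $\Delta$ jobs. The input is fixed, so the entries so far determine the round, the queue, the phases and all the distributions $p_c$. In particular, they determine the next job to be placed.

Let $\omega$ be a possible sequence of $R$ entries, $P$ of which are resets. For each entry $(s,F)$ and each $c'\in F$, the sequence identifies the latest placement of $c'$ and requires its outcome to be $s$. These placements are all distinct.

Between such a placement and the reset, $c'$ stayed in one phase and $s$ was not reset. Hence $p_{c'}(s)$ did not decrease. By the chain rule,
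\begin{equation}
\label{eq:prob}
\Pr[\omega]\le\prod_{(s,F)}\ \prod_{c'\in F}p_{c'}(s),
\end{equation}
where each factor is evaluated just before its reset.

Give a blank entry weight $1/2$. Give an entry $(s,F)$ caused by the placement of $c$ the weight
\[
\tfrac12\,p_c(s)\,e^{-16\lambda}\prod_{c'\in F\setminus\{c\}}16\,p_{c'}(s).
\]
After any sequence of entries, the possible next entries have total weight at most
\[
\tfrac12+\tfrac12\sum_sp_c(s)\,e^{-16\sum_{c'}p_{c'}(s)}\prod_{c'}\bigl(1+16\,p_{c'}(s)\bigr)\le1 .
\]
Let $W(\omega)$ be the product of the weights of the entries of $\omega$. It follows that $\sum_\omega W(\omega)\le1$, summed over the possible sequences of length $R$.

By \eqref{eq:prob} and Lemma~\ref{lem:phases},
\[
\Pr[\omega]\le W(\omega)\,2^R\,16^{-(\Delta-1)P}e^{48U}\le W(\omega)\exp(0.7R-2\Delta P+48U).
\]
Our choice of $\Delta$ gives $U=\Delta P/100+Bm$. Every placement either is the job's first in a phase or follows its eviction in a reset. Thus
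\[
R\le\Phi+\Delta P\le1.01\,\Delta P+Bm .
\]
The exponent is therefore at most
\[
0.7R-1.52\,\Delta P+48Bm\le-0.8R+50Bm .
\]
Summing over $\omega$, the probability of at least $R$ placements is at most $\exp(-0.8R+50Bm)$. Both remaining claims follow. \enp

\begin{theorem}
\label{thm:main}
For every integer $2\le q\le\log\log n$, there is an $O(q)$-competitive randomized algorithm for unit jobs with arbitrary permitted sets, under arrivals and departures, whose expected amortized number of reassignments is
\[
O\bigl(q^2(\log n)^{2/q}(\log\log n)^2\bigr).
\]
The implied constants are absolute, and the load bound holds on every execution.
\end{theorem}

\emph{Proof.} By Theorem~\ref{thm:stops}, Lemma~\ref{lem:red} applies with $\beta=2000q$ and $\gamma=64B=O(q^2K^2\rho^2)$. \enp

\begin{corollary}
For each fixed $\epsilon\in(0,1)$ and all large $n$, ratio $O(1/\epsilon)$ is achievable with $O(\log^\epsilon n)$ expected amortized reassignments. Ratio $O(\log\log n)$ is achievable with $O((\log\log n)^4)$.
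\end{corollary}

\emph{Proof.} Take $q=\lceil3/\epsilon\rceil$ and $q=\lfloor\log\log n\rfloor$, respectively. \enp

\section{Algorithm Complexity}
\label{sec:cx}

A round requires one maximum flow computation, for $M_t$. Only the epochs containing the current round need to be stored, together with one cell per band. Each job enters at most $L$ cells and bids at most $2\rho$ times in each. These bids do not move any job. A reset updates at most one counter per present job. The tiers of Appendix B need only feasibility tests, which are again flow computations. The expected running time is thus polynomial in the size of the input. The credits and the plans appear only in the analysis.

\section{A Numerical Example}
\label{sec:ex}

The following toy case illustrates Lemma~\ref{lem:credit}. Let $\tau=3$, and let a machine be reset $1,0,2,4$ times in rounds $0,1,2,3$. These rounds defer $1,0,2,3$ units of credit. Merging rounds $0$ and $1$ releases nothing, and merging rounds $2$ and $3$ releases $2$ units. Merging the two pairs releases $1$ unit and defers $3$.

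On the chain that starts at round $3$, the added epochs have capped counts $2$ and $1$. These are exactly the surpluses, because round $3$ already holds $\tau$ units. On the chain that starts at round $0$, the capped counts are $0$ and $3$, while the surpluses are $0$ and $1$. The deficit of $2$ is what the extra term $\tau$ covers. A job incurs such a deficit once per machine that it follows, however long the chain is.

\section{Conclusions and Future Work}
\label{sec:end}

Logarithmically many reassignments are not needed for constant-competitive load balancing of temporary unit jobs, whatever their permitted sets. Any positive power of $\log n$ suffices. With ratio $O(\log\log n)$, a power of $\log\log n$ suffices.

We do not claim that this trade-off is optimal, and the constants have not been tuned. The factor $q$ in the ratio arises because each surplus is spent at $q$ scales. Removing it could give an absolute constant ratio with a power of $\log\log n$ reassignments.

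Theorem~\ref{thm:stops} uses the assumption that the input is fixed in advance, so deterministic algorithms and adaptive adversaries remain to be treated. Jobs of unequal sizes are a further direction.

\section{Appendix}

\subsection{Proof of Proposition~\ref{prop:auction}}

A bid made after $b$ earlier ones requires $(3/2)^b\le L$. A job therefore bids at most $1+\log_{3/2}L\le2\rho$ times.

Prices never decrease, and a slot of positive price is always occupied. Let $b_c$ be the total number of bids of $c$, and put $u_c=(3/2)^{b_c}$. The final prices sum to $Z=\sum_c2(u_c-1)$, so
\[
\sum_cu_c=Z/2+E .
\]

Fix an assignment of $G$ with loads at most $a$. For $c\in G$, let $\mu_c$ be the least final price on the machine that this assignment gives to $c$. Each machine has $2a$ slots, so $\sum_{c\in G}\mu_c\le Z/2$.

If $c\in G$ holds a slot at the end, its price is at most $\mu_c+u_c$. If $c\in G$ was dropped, then $L<\mu_c+u_c$. A slot held by a job outside $G$ has price at most $L$. Let $\delta$ be the number of dropped jobs of $G$. Adding these inequalities gives
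\[
Z+L\delta\le Z/2+(Z/2+E)+gL,
\]
so $\delta\le g+E/L$. \enp

\subsection{Proof of Lemma~\ref{lem:red}}

\emph{Forming rounds.} Suppose first that the present jobs are always $a$-feasible, for a known $a$. A new job waits on any permitted machine. After every $a$ arrivals, begin a round consisting of all the jobs then present. Departing jobs are removed at once, and the algorithm for Problem~\ref{pr:rounds} learns of this in the next round. The load is at most $(\beta+1)a$.

After $2^L\ge n$ rounds, restart that algorithm and treat the present jobs as new. There are at most $an$ of them, and at least $an$ arrivals have occurred since the previous start. The expected number of placements is thus $O(\gamma)$ per arrival.

\emph{Tracking the optimum.} Keep tiers $J_0,J_1,\dots$, where $J_i$ is $2^i$-feasible and is scheduled as above with $a=2^i$. A new job enters the lowest tier that remains feasible with it. The index of that tier is at most $\lceil\log\OPT\rceil$.

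After each update, while the highest nonempty tier $i$ has $2^i\ge8\,\OPT$, \emph{flush} it: remove all its jobs and insert them again. They go to lower tiers. Afterwards every nonempty tier has $2^i<8\,\OPT$, so the total load is $O(\beta)\cdot\OPT$. These operations are deterministic, so the input of each tier is independent of the random choices.

It remains to count the flushed jobs. Say that a job $c$ is \emph{confined} to a set $V$ of machines if $\Gamma(c)\subseteq V$. Consider a flush of tier $i$, and the period since that tier last became nonempty.

Each flushed job $c$ was refused by tier $i-1$ in this period. By Hall's theorem, there is a set $V_c\supseteq\Gamma(c)$ to which exactly $2^{i-1}|V_c|$ jobs of $J_{i-1}$ were confined at that moment. In any assignment of $J_{i-1}$ with loads at most $2^{i-1}$, these jobs fill every machine of $V_c$.

Let $V$ be the union of the sets $V_c$, and take these sets in any order. The jobs filling a machine of $V_c$ that lies in no earlier set are confined to no earlier set, so they have not been counted before. Hence at least $2^{i-1}|V|$ distinct jobs confined to $V$ belonged to $J_{i-1}$ during the period.

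At the time of the flush, at most $\OPT\cdot|V|\le2^{i-3}|V|$ present jobs are confined to $V$, and the flushed jobs are among them. Tier $i-1$ is not flushed while tier $i$ is nonempty, so during the period it loses jobs only by departure. Thus at least $3\cdot2^{i-3}|V|$ jobs departed from it, which is at least three times the number flushed.

The periods of a given tier are disjoint, and each departure is from one tier. The total number of reinsertions is therefore at most one third of the number of departures. \enp

\begin{thebibliography}{99}
\bibitem{ANR} Y. Azar, J. Naor and R. Rom, ``The competitiveness of on-line assignments,'' \emph{J. Algorithms}, 1995.
\bibitem{ABK} Y. Azar, A. Z. Broder and A. R. Karlin, ``On-line load balancing,'' \emph{Theoret. Comput. Sci.}, 1994.
\bibitem{PW} S. Phillips and J. Westbrook, ``On-line load balancing and network flow,'' \emph{Algorithmica}, 1998; also STOC 1993.
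\bibitem{AAPW} B. Awerbuch, Y. Azar, S. Plotkin and O. Waarts, ``Competitive routing of virtual circuits with unknown duration,'' SODA 1994.
\bibitem{West} J. Westbrook, ``Load balancing for response time,'' \emph{J. Algorithms}, 2000; also ESA 1995.
\bibitem{GKS} A. Gupta, A. Kumar and C. Stein, ``Maintaining assignments online: matching, scheduling, and flows,'' SODA 2014.
\bibitem{BKPPS} A. Bernstein, T. Kopelowitz, S. Pettie, E. Porat and C. Stein, ``Simultaneously load balancing for every $p$-norm, with reassignments,'' ITCS 2017.
\bibitem{BF} G. S. Brodal and R. Fagerberg, ``Dynamic representations of sparse graphs,'' WADS 1999.
\bibitem{HW} S. Hiken and N. Wein, ``Dynamic edge orientation on low-arboricity graphs: breaking the $\log n$ barrier,'' arXiv:2611.10161, 2026.
\bibitem{LL} ``Dynamic graph orientation in $O(\log\log n)$ amortized time,'' arXiv:2612.09982, 2026.
\bibitem{IL} ``Dynamic edge orientation in iterated logarithmic time,'' arXiv:2612.13679, 2026.
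\bibitem{AUE} M. A. Antepli, E. Uysal-Biyikoglu and H. Erkal, ``Optimal packet scheduling on an energy harvesting broadcast link,'' arXiv:1010.4876, 2010.
\bibitem{UG} E. Uysal-Biyikoglu and A. El Gamal, ``On adaptive transmission for energy efficiency in wireless data networks,'' \emph{IEEE Trans. Inf. Theory}, 2004.
\bibitem{KS} H. Kaplan and S. Solomon, ``Dynamic representations of sparse distributed networks: a locality-sensitive approach,'' arXiv:1802.09515, 2018.
\bibitem{Bert} D. P. Bertsekas, ``The auction algorithm: a distributed relaxation method for the assignment problem,'' \emph{Ann. Oper. Res.}, 1988.
\bibitem{LW} N. Littlestone and M. K. Warmuth, ``The weighted majority algorithm,'' \emph{Inform. Comput.}, 1994.
\bibitem{MT} R. A. Moser and G. Tardos, ``A constructive proof of the general Lov\'asz local lemma,'' \emph{J. ACM}, 2010.
\end{thebibliography}

\end{document}
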